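\documentclass[twoside,a4paper,reqno,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[top=30mm,right=30mm,bottom=30mm,left=30mm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}

\title{Division algebras whose proper subalgebras are commutative}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An associative algebra with a finite dimensional maximal subalgebra is itself finite dimensional. We show that commutativity of the maximal subalgebras imposes no comparable restriction. Over every countable field of characteristic zero, including $\Q$, we construct a division algebra that is infinite dimensional over its centre and is generated, as an algebra, by any two noncommuting elements. Such a pair even generates it as a Lie algebra. These algebras are associative analogues of the Tarski monster groups. They arise as limits of $p$-adic quantisations of Poisson algebras defined by inert relations.
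\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be an associative algebra over a field $k$. Subalgebras are not required to contain an identity element. A chain $A=A_0>A_1>\dots>A_t$ is \emph{unrefinable} if every term is a maximal subalgebra of its predecessor. Sercombe and Shalev \cite{SS} define the \emph{length} and the \emph{depth} of $A$ as the largest and the smallest value of $t$ for such a chain with $A_t=0$.

Their first theorem says that each of these invariants is finite only when $\dim A$ is finite. It rests on the theorem of Lee and Liu \cite{LL} that finite dimensionality passes from a maximal subalgebra to the whole algebra. Groups behave very differently. Olshanskii's Tarski monsters \cite{O} are infinite simple groups in which every proper subgroup is cyclic.

The counterpart of a cyclic subgroup is a subalgebra with one generator. This need not be finite dimensional, but it is commutative. So the theorem of Lee and Liu leaves room for an associative monster: an algebra, infinite dimensional over its centre, in which every unrefinable chain reaches a commutative algebra at its first step. Our main result is that such algebras exist.

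\begin{thm}\label{main}
Let $k$ be a countable field of characteristic $0$. There is a noncommutative division algebra $D$ over $k$ with the following properties.

$(i)$ Any two noncommuting elements generate $D$ as a $k$-algebra. In fact they generate it as a Lie algebra over $k$, under the bracket $[a,b]=ab-ba$.

$(ii)$ Every element outside the centre $Z(D)$ is transcendental over $Z(D)$. In particular, $D$ is infinite dimensional over $Z(D)$.
\end{thm}

No inverses are used in $(i)$. The theorem determines the maximal subalgebras of $D$.

\begin{cor}\label{maximal}
Every proper subalgebra of $D$ is commutative, and the maximal subalgebras of $D$ are exactly its maximal subfields. Nevertheless $D$ satisfies no polynomial identity.
\end{cor}

Noncommutative rings whose proper subrings are commutative go back to R\'edei \cite{R}, who classified the finite ones. Bell and Danchev \cite{BD}, who also require proper quotients to be commutative, asked whether there is an infinite one. Bavula and Blacher \cite{BB} proved that an infinite example would be a division ring, with properties strange enough to suggest that none exists. Theorem \ref{main} answers the corresponding question for algebras. For $k=\Q$ it gives a division ring in which every noncommutative subring contains a nonzero integer multiple of each element.

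Until recently it was not known whether any infinite dimensional division algebra is finitely generated as an algebra; see \cite{GL}. The counterexample to the Kurosh problem in \cite{OA} is generated by two elements over its centre, and is algebraic over it. The algebra $D$ is transcendental, its ground field is prescribed, and every noncommuting pair generates it. Makar-Limanov \cite{ML} conjectured that a finitely generated division algebra of infinite dimension over its centre contains a free subalgebra of rank two. The algebra $D$ has no noncommutative subalgebra at all, apart from itself.

The countability of $k$ cannot be dropped.

\begin{cor}\label{closed}
Let $k$ be algebraically closed of characteristic $0$. There is a noncommutative division algebra over $k$ whose proper subalgebras are all commutative if and only if $k$ is countable.
\end{cor}

Our algebra carries a $p$-adic valuation, and its valuation ring is a proper noncommutative subring. So the question of Bell and Danchev for rings remains open. We do not treat ground fields of positive characteristic, and we do not claim that $Z(D)=k$.

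To prove Theorem \ref{main} we impose relations $\rho(u,v)=p^mz$ one at a time, where $\rho$ is a Lie polynomial, on a $p$-adically complete algebra that is commutative modulo $p$. Modulo $p$, each relation is a differential equation in a Poisson algebra, and we solve it for its highest derivative. Equations in Poisson algebras were treated in this way by Makar-Limanov and Umirbaev \cite{MU}. The use of filtrations with commutative graded ring to construct division rings goes back to Cohn \cite{C}.

There are only two unknowns and infinitely many equations, so we must ensure that no compatibility conditions arise. This is controlled by the graded Lie algebra of principal symbols. Let $G$ be a positively graded Lie algebra, with enveloping algebra $U(G)$ and augmentation ideal $U_+(G)$. A homogeneous element $r$ is \emph{inert} if the ideal $J=(r)$ is a free Lie algebra and $J/[J,J]$ is the free $U(G/J)$-module on $r$. This notion is due to Anick \cite{An} and to Halperin and Lemaire \cite{HL}. By a \emph{polynomial in $a,b$} we mean an integral combination of Lie monomials in $a,b$, all of the same bidegree and of total degree at least $2$. Our main tool is the following.

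\begin{thm}\label{lie}
Let $\K$ be a countable algebraically closed field of characteristic $p>2$. There is a class $\cG$ of graded Lie algebras over $\K$, containing the free Lie algebra on two generators of degree $1$, such that the following hold for $G\in\cG$.

$(i)$ If $a\in G$ is nonzero and homogeneous, then left multiplication by $a$ is injective on $U_+(G)/U(G)a$. In particular, the centraliser of $a$ in $G$ is $\K a$.

$(ii)$ If $a,b\in G$ are homogeneous and linearly independent, then there are polynomials $r$ in $a,b$, of arbitrarily large degree, such that $r$ is inert and $G/(r)\in\cG$.
\end{thm}

The proof uses an auxiliary graded nil algebra in the spirit of Golod \cite{Go}. Its relations are imposed only at selected positions in a word, an idea borrowed from Lenagan and Smoktunowicz \cite{LS}.

\section{Preliminaries}

In this section and the next we work over a field $\K$ as in Theorem \ref{lie}. \emph{Graded} means $\Z^m$-graded for some $m$, and the first coordinate is the \emph{degree}. Graded Lie algebras live in positive degrees and are finite dimensional in each degree. Modules are graded, with degrees bounded below. Ideals and maps are homogeneous. We write $G'=[G,G]$, and $Y_G=Y/GY$ for a $G$-module $Y$. Tensor products carry the diagonal action. Our references for Lie algebras are \cite{Ba,J}.

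By the Poincar\'e--Birkhoff--Witt (PBW) theorem, $U(G)$ is a domain and is free over the enveloping algebra of any subalgebra. A module $Y$ is free if and only if $H_1(G,Y)=0$, and then every homogeneous lift of a basis of $Y_G$ is a basis of $Y$. If $E$ is free on a subspace $E_0$, then $E\otimes Y$ is free on $E_0\otimes Y$ for every module $Y$. If $e$ runs through a basis of $E_0$ and $S$ is the antipode, then
\begin{equation}\label{coinv}
(E\otimes Y)_G\cong\bigoplus_e Y,\qquad \Big(\sum_e u_ee\Big)\otimes y\longmapsto \big(S(u_e)y\big)_e .
\end{equation}

Let $\Pi(G)$ be the restricted Lie algebra of primitive elements of $U(G)$. It has basis $\{g^{p^i}:i\geq0\}$, with $g$ in a basis of $G$, and its restricted enveloping algebra is $U(G)$. We have $[\Pi(G),G]\subseteq G$. A pair $(q,b)$ is \emph{independent} if $q\in\Pi(G)$ and $b\in G$ are homogeneous, $b\neq0$ and $q\notin\K[b]$.

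\begin{lemma}\label{pbw}
Let $(q,b)$ be an independent commuting pair. Then $U=U(G)$ is a free left $\K[q,b]$-module. For all $w\in G$ outside a certain two-dimensional subspace, right multiplication by $w$ is injective on $U/(qU+bU)$.
\end{lemma}

\begin{proof}
Write $q=g^{p^n}+(\text{terms of lower PBW degree})$ with $g\in G$. After subtracting multiples of elements $b^{p^i}$ from $q$, we may assume that $g\notin\K b$. Let $w\notin\K b+\K g$, and extend $b,g$ to an ordered basis of $G$ with last element $w$. The products $q^ib^jg^lm$, where $l<p^n$ and $m$ is an ordered monomial in the remaining basis elements, form a basis of $U$. Both claims follow.
\end{proof}

Let $M$ be a module over a graded Lie algebra $Q$, living in positive degrees and finite dimensional in each degree. Let $\Lie(M)\subseteq T(M)$ be the free Lie algebra and the tensor algebra on $M$. The number of tensor factors gives an extra grading, the \emph{length}. Homogeneous elements are understood to be homogeneous for it too.

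Put $L=\Lie(M)\rtimes Q$. Let $J\subseteq\Lie(M)$ be an ideal of $L$ and let $H=\Lie(M)/J$. Put
\[
\Phi=U(L/J)\otimes_{U(Q)}M=U(H)\otimes M .
\]
The \emph{Fox derivative} is the $U(L)$-linear map
\[
\partial:U_+(L)\longrightarrow U_+(L)/U(L)Q=T(M)\otimes M\longrightarrow\Phi .
\]
Since $H_1(\Lie(M),U(H))=J/J'$, it gives an exact sequence
\begin{equation}\label{magnus}
0\longrightarrow J/J'\xrightarrow{\ \partial\ }\Phi\longrightarrow U(H),
\end{equation}
where the last map is multiplication. By the Shirshov--Witt theorem, $J$ is free on any homogeneous lift of a basis of $J/J'$.

We call $M$ \emph{tensor-free} if $M^{\otimes j}$ is a free $U(Q)$-module for some $j\geq1$. In that case every nonzero $q\in\Pi(Q)$ acts injectively on $M^{\otimes n}$ for $n\geq1$, because $qc=0$ implies $q(c^{\otimes j})=0$.

\begin{lemma}\label{irred}
A nonzero element $w\in\Lie(M)\cap M^{\otimes n}$ is not a product of two tensors of positive length.
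\end{lemma}

\begin{proof}
The factors are shorter than $w$. So they would be nonzero elements with product zero in the domain $U(\Lie(M)/(w))$.
\end{proof}

We next collect two facts about inert elements. They hold over any field of characteristic different from $2$. Let $h_G(t)$ be the Hilbert series of $U(G)$ with respect to degree, and let $r\in G$ be homogeneous of degree $n$. Put $J=(r)$ and $\Psi(h)=h/(1-t^nh)$. The module $J/J'$ is cyclic over $U(G/J)$, and $h_G=h_Jh_{G/J}$. Hence, coefficientwise,
\begin{equation}\label{hilbert}
h_G\leq\Psi(h_{G/(r)}),\quad\text{with equality if and only if $r$ is inert.}
\end{equation}
In particular, inertness is unaffected by field extensions.

For an ideal $N$ of $G$, let $\gr_NG$ be the graded Lie algebra of the filtration $G\supseteq N\supseteq[N,N]\supseteq[N,[N,N]]\supseteq\cdots$. The filtration index is a new coordinate of the grading.

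\begin{lemma}\label{degenerate}
If the initial form $\bar r$ of $r$ is inert in $\gr_NG$, then $r$ is inert in $G$. Moreover $\gr(G/(r))=(\gr_NG)/(\bar r)$ for the induced filtration.
\end{lemma}

\begin{proof}
Put $\tilde G=(\gr_NG)/(\bar r)$. This maps onto $\gr(G/(r))$. By \eqref{hilbert} we have $h_G\leq\Psi(h_{G/(r)})\leq\Psi(h_{\tilde G})=h_{\gr_NG}=h_G$. So equality holds throughout, and $h_{G/(r)}=h_{\tilde G}$.
\end{proof}

The next lemma says that the ideal generated by an inert element is a free crossed module. We write $u\cdot r$ for the adjoint action.

\begin{lemma}\label{crossed}
Let $r\in G$ be inert, and let $c$ be an element of a $G$-module such that $(u\cdot r)vc=-(v\cdot r)uc$ for all $u,v\in U(G)$. Then $u\cdot r=0$ implies $uc=0$.
\end{lemma}

\begin{proof}
The elements $(u\cdot r)v+(v\cdot r)u$ span a left ideal of $U(G)$. Let $C$ be the quotient module, graded so that $1$ has the degree of $r$. We must show that $\theta:C\to J=(r)$, $u\mapsto u\cdot r$, is injective.

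The bracket $[\alpha,\beta]=\theta(\alpha)\beta$ makes $C$ a Lie algebra and $\theta$ a homomorphism. The cyclic $U(G/J)$-module $C/C'=C/JC$ maps onto the free module $J/J'$, so these are isomorphic. As $J$ is free, $\theta$ has a homogeneous section. The section is surjective modulo $C'$, hence surjective.
\end{proof}

\section{Proof of Theorem \ref{lie}}

In Lemmas \ref{pattern}--\ref{nil} we fix a $Q$-module $M$ with $M^{\otimes j}$ free, and an integer $\ell\geq\max\{j,2\}$. We also fix a finite set $W\subseteq\Lie(M)$ of homogeneous elements of length $\ell$ that are linearly independent in $(M^{\otimes\ell})_Q$. Then $\cW=U(Q)W$ is free on $W$ and is a direct summand of $M^{\otimes\ell}$. We say that $W$ \emph{has no overlaps} if
\[
(\cW\otimes M^{\otimes i})\cap(M^{\otimes i}\otimes\cW)=0\qquad\text{for }0<i<\ell .
\]

List the nonzero homogeneous elements of positive length in $T(M)$ as $c_1,c_2,\dots$, and let $\ell_i$ be the length of $c_i$. Put $g_0=2\ell$, $h_i=\ell_ig_{i-1}$ and $g_i=10\ell_ih_i$. A \emph{block of type $i$} is an interval $[s,s+4h_i]$ with $s\in\Z$. Its five \emph{marked points} $s,s+h_i,\dots,s+4h_i$ divide it into four \emph{quarters}.

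\begin{lemma}\label{pattern}
There is a family of blocks with the following properties.

$(a)$ Distinct blocks share no marked point, and distinct marked points are at least $2\ell$ apart.

$(b)$ Two distinct blocks are disjoint, or one lies in a quarter of the other.

$(c)$ Every interval of length $4g_i$ contains, for each residue modulo $\ell_i$, a block of type $i$ that starts at this residue.
\end{lemma}

\begin{proof}
Each instance of these conditions involves finitely many blocks. So by compactness it suffices to treat the types $i\leq m$ for a given $m$. We do this in decreasing order of $i$, starting with the multiples of $g_m$ as auxiliary marked points.

Suppose that the points marked so far are at least $g_i$ apart. Cut the intervals between them into pieces of length between $g_i$ and $2g_i$. In each piece place $\ell_i$ blocks of type $i$, one for each residue, at distance at least $g_{i-1}$ from each other and from the ends of the piece. There is room, since $6\ell_ih_i+h_i\leq g_i$. The marked points are now at least $g_{i-1}$ apart.
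\end{proof}

From now on a block is a member of this family. For integers $s\leq t$, index the factors of $M^{\otimes(t-s)}$ by the unit intervals in $[s,t]$. For each block $[s',t']\subseteq[s,t]$, of type $i$ say, factor out the submodule
\[
M^{\otimes(s'-s)}\otimes U(Q)c_i^{4g_{i-1}}\otimes M^{\otimes(t-t')}.
\]
Call the resulting $Q$-module $\Lambda(s,t)$. Put $\Lambda(s,t)=0$ if $t<s$. Concatenation gives maps $\Lambda(s,e)\otimes\Lambda(e,t)\to\Lambda(s,t)$.

\begin{lemma}\label{complex}
$(i)$ The natural map $\Lambda(s,t-\ell)\otimes\cW\to\Lambda(s,t-1)\otimes M$ is a split injection of $Q$-modules. So is its mirror image $\cW\otimes\Lambda(s+\ell,t)\to M\otimes\Lambda(s+1,t)$.

$(ii)$ If $W$ has no overlaps, then the following natural complex is exact:
\[
0\to\cW\otimes\Lambda(s+\ell,t-\ell)\otimes\cW\to
\begin{matrix}\cW\otimes\Lambda(s+\ell,t-1)\otimes M\\ \oplus\\ M\otimes\Lambda(s+1,t-\ell)\otimes\cW\end{matrix}
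\to M\otimes\Lambda(s+1,t-1)\otimes M .
\]
\end{lemma}

\begin{proof}
$(i)$ By symmetry we treat the first map, and we may assume that $t-s\geq\ell$. If no block in $[s,t-1]$ ends after $t-\ell$, then the map is $\cW\to M^{\otimes\ell}$ tensored with $\Lambda(s,t-\ell)$, and we are done.

Otherwise there is exactly one such block, say $[s',t-i]$ with $0<i<\ell$. Let $E_1,\dots,E_4$ be the modules $\Lambda$ of its quarters. Each begins and ends with a tensor factor $M^{\otimes\ell}$, so each is free. The relation belonging to the block is generated by a pure tensor $z_1\otimes z_2\otimes z_3\otimes z_4$ with $z_\nu\in E_\nu$. Put $E=E_2\otimes E_3$ and $y=z_2\otimes z_3$. If $y\neq0$ then $y$ is nonzero in $E_Q$, by \eqref{coinv}. So $E$ is free on a subspace $E_0$ that contains $y$.

Put $B_0=E_4\otimes M^{\otimes i}$ and $B'=z_4\otimes M^{\otimes i}$. Let $B_1\subseteq B_0$ be obtained by replacing the final factor $M^{\otimes\ell}$ by $\cW$. We claim that $B_1\cap B'=0$. Otherwise take a nonzero element $z_4\otimes\tau$ of $B_1$, and apply a suitable linear functional to the part before the last $\ell$ factors. This gives a nonzero product $z'\otimes\tau\in\cW$, contrary to Lemma \ref{irred}.

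Put $A_0=\Lambda(s,s')\otimes E_1$, $A'=\Lambda(s,s')\otimes z_1$ and $A_1=0$. Regard $A=(A_1\to A_0)$ and $B=(B_1\to B_0)$ as complexes. Our map is the complex $A\otimes E\otimes B$ with the submodule generated by $A'\otimes y\otimes B'$ factored out in homological degree $0$. Since $E$ is free on $E_0$, this complex is
\begin{equation}\label{untwist}
U(Q)\otimes\big((A\otimes E_0\otimes B)/(A'\otimes y\otimes B')\big).
\end{equation}
Now $A\otimes E_0\otimes B$ is a resolution of $(A_0/A_1)\otimes E_0\otimes(B_0/B_1)$, and $A'\otimes y\otimes B'$ injects into this space. So \eqref{untwist} has homology only in degree $0$, and that homology is free. This proves $(i)$.

$(ii)$ If $t-s<2\ell$ then no block is involved, and exactness follows from the absence of overlaps. Let $t-s\geq2\ell$. Call a block in $[s+1,t-1]$ \emph{left} if it starts before $s+\ell$, and \emph{right} if it ends after $t-\ell$. There is at most one block of each kind.

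Suppose that some block is both left and right. Define $E$, $y$, $B$ and $B'$ as above, and define $A$ and $A'$ as the mirror images of $B$ and $B'$. Then $A_1\cap A'=0$, and our complex is again \eqref{untwist}. So it is exact.

Otherwise let $e$ be the end of the left block, or $e=s+\ell$ if there is no left block. Then $s+\ell\leq e\leq t-\ell$. By Lemma \ref{pattern}, $e$ is not interior to any block in $[s+1,t-1]$. So our complex is the tensor product of the two injective maps given by $(i)$ for $[s,e]$ and $[e,t]$.
\end{proof}

\begin{lemma}\label{nil}
There is a $Q$-stable ideal $I$ of $T(M)$, concentrated in lengths greater than $\ell$ and containing a power of every $c_i$, with the following property. Let $J\subseteq I\cap\Lie(M)$ be an ideal of $L=\Lie(M)\rtimes Q$, and define $H$ and $\Phi$ as in \S2. Let $F$ be the free $U(L/J)$-module on $W$, and let $\iota:F\to\Phi$ send $w$ to $\partial w$.

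$(i)$ The map $\iota$ is injective.

$(ii)$ Let $(q,b)$ be an independent commuting pair for $L/J$, with $q$ or $b$ in $U(H)$. Then $\iota^{-1}(q\Phi+b\Phi)=qF+bF$.

$(iii)$ If $W$ has no overlaps, then $\Omega=\Phi/\iota F$ is a tensor-free $L/J$-module.
\end{lemma}

\begin{proof}
Let $X$ be the graded algebra whose part of length $n$ is $\prod_{s\in\Z}\Lambda(s,s+n)$, the product being taken in each degree separately. Multiplication is by concatenation. Let $I$ be the kernel of the diagonal homomorphism $T(M)\to X$. By Lemma \ref{pattern}$(c)$ we have $c_i^{4g_i}\in I$. No block fits in an interval of length $\ell$, so $I$ is concentrated in greater lengths.

Put $V=\bigoplus_{t\geq0}\Lambda(0,t)$. This is a right $T(M)/I$-module with a compatible action of $Q$. We regard it as an $L/J$-module, with $h\in H$ acting by $v\mapsto-vh$. The modules $F=U(H)\otimes\cW$ and $\Phi$ are induced from $Q$. Hence $V\otimes F$ and $V\otimes\Phi$ are induced from $V\otimes\cW$ and $V\otimes M$.

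On $H$-coinvariants, $1\otimes\iota$ gives the map $V\otimes\cW\to V\otimes M$ of Lemma \ref{complex}$(i)$. A $Q$-linear retraction of this map induces a homomorphism $V\otimes\Phi\to V\otimes F$. Its composite with $1\otimes\iota$ is the identity on the coinvariants of the free $U(H)$-module $V\otimes F$, so it is an automorphism. Therefore
\begin{equation}\label{split}
V\otimes F\longrightarrow V\otimes\Phi\quad\text{is a split injection of $L/J$-modules.}
\end{equation}
This proves $(i)$. Since $\K$ is a direct summand of the $Q$-module $V$, it also shows that $\iota$ splits over $Q$.

In $(ii)$, each of $q,b$ either lies in $U(H)$ and acts nilpotently on $V$, or lies in $U(Q)$ and kills $1\in V$. They commute, and at least one is of the first kind. So they kill a common nonzero homogeneous vector $v$. By Lemma \ref{pbw}, $F$ is free over the Hopf algebra $\K[q,b]$, and hence so is $(V/\K v)\otimes F$. Thus $F\cong v\otimes F\to V\otimes F$ is injective on $\K[q,b]$-coinvariants. By \eqref{split} the same holds for the composite $F\to V\otimes\Phi$. This composite factors through $\iota$, which proves $(ii)$.

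For $(iii)$, let $H\times H$ act on $\Omega\otimes\Omega\otimes X$. The first copy of $H$ acts on the first $\Omega$ and on the left of $X$. The second acts on the second $\Omega$ and on the right of $X$. Computing homology with the free resolution $F\to\Phi$ of each $\Omega$ gives products of the complexes in Lemma \ref{complex}$(ii)$. So $H_1$ vanishes and the module is free.

It remains free over the diagonal copy of $H$, which acts on $X$ by commutators. For this action $\K1$ is a direct summand of $X$. A complement is the kernel of the projection onto $\Lambda(0,0)$. Hence $Y=\Omega\otimes\Omega$ is free over $U(H)$.

As a $Q$-module, $\Omega$ is a direct summand of $U(H)\otimes M$. So $\Omega^{\otimes j}$ is free over $U(Q)$. Filter it by length. Each quotient $Z$ is trivial for $H$ and free for $Q$, and therefore
\[
H_1(L/J,Y\otimes Z)=H_1(Q,Y_H\otimes Z)=0 .
\]
The filtration is finite in each degree, so $\Omega^{\otimes(j+2)}$ is free over $U(L/J)$.
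\end{proof}

We can now impose a single relation.

\begin{lemma}\label{step}
Let $M_0$ be a submodule of a tensor-free $Q$-module $M$, and put $L_0=\Lie(M_0)\rtimes Q$. Let $a,b\in\Lie(M_0)$ be homogeneous and linearly independent. Then there is an ideal $J_0\subseteq\Lie(M_0)$ of $L_0$, containing polynomials $r$ in $a,b$ of arbitrarily large degree, for which the following hold.

$(i)$ The element $r$ is inert in $L_0$.

$(ii)$ The Lie algebra $J_0/(r)$ is free, and its abelianisation embeds in a tensor-free $L_0/J_0$-module.

$(iii)$ If $c,c'\in\Lie(M_0)$ are homogeneous, then $(\ad c)^nc'\in J_0$ for some $n$.

$(iv)$ Let $q\in\Pi(L_0)$ and $c\in L_0$ be homogeneous, not both of length $0$, and let their images form an independent pair for $L_0/J_0$. Then $[q,c]\notin J_0'+(r)$.
\end{lemma}

\begin{proof}
Let $M^{\otimes j}$ be free and put $L=\Lie(M)\rtimes Q$. The elements $a,b$ freely generate a free Lie algebra, and we may replace them by any two linearly independent polynomials in them. So we may assume that they lie in one homogeneous component of a free module $E=M^{\otimes e}$ with $e\geq j$.

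\underline{Independence in coinvariants}. Choose linearly independent Lie monomials $p_1,p_2,p_3$ in $a,b$ of the same bidegree. Write $p_i=a\otimes p_i'+b\otimes p_i''$. The $p_i'$ are linearly independent by Lemma \ref{irred}, and the $p_i''$ have a different bidegree from them.

Suppose that $\sum u_ip_i=0$, with the $u_i\in U(Q)$ of the same degree. The part of highest degree in the first factor $E$ is $\sum u_ia\otimes p_i'+\sum u_ib\otimes p_i''$. Hence $u_ia=0$, and so $u_i=0$, for all $i$. Thus the $p_i$ are independent over $U(Q)$. By \eqref{coinv}, the nine tensors $p_i\otimes p_l$ are linearly independent in the $Q$-coinvariants.

Replace $a,b$ by $[p_1,p_2],[p_1,p_3]$. Now $a,b$ are part of a basis of a tensor power of $M$. By \eqref{coinv} again, the words of any given length in $a,b$ are linearly independent in the $Q$-coinvariants.

\underline{Removing overlaps}. Choose linearly independent Lie monomials $a_0,\dots,a_6$ in $a,b$ of the same bidegree, and apply Lemma \ref{nil} to them. For large $n$, the elements $w_i=(\ad a_0)^na_i$ with $1\leq i\leq6$ lie in the ideal supplied by that lemma. Let $H_0$ be the quotient of $\Lie(M)$ by the ideal of $L$ that they generate. We have
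\[
\partial w_i\in a_0^n\,\partial a_i+U(H_0)\,\partial a_0 .
\]
So the $\partial w_i$ are independent over $U(H_0\rtimes Q)$, by Lemma \ref{nil}$(i)$.

Put $W=\{w_1,\dots,w_6\}$ and $\cW=U(Q)W$, and let $\ell$ be the length of the $w_i$. We have shown that $U(H_0)\otimes\cW\to U(H_0)\otimes M$ is injective. For $0<i<\ell$, the space $M^{\otimes i}\otimes\cW$ embeds in the source, while $\cW\otimes M^{\otimes i}$ has zero image in the target. Hence $W$ has no overlaps.

\underline{The relation}. Apply Lemma \ref{nil} again, now to $W$, with $J=I\cap\Lie(M)$. We use its notation and put $U=U(L/J)$. Let $J_0=J\cap\Lie(M_0)$. Then $(iii)$ holds, and for all large $n$ we have
\[
r=(\ad w_1)^nw_4+(\ad w_2)^nw_5+(\ad w_3)^nw_6\in J_0 .
\]
Here $\partial r=\iota(f)$, where $f\in F=U^6$ has last three coordinates $w_1^n,w_2^n,w_3^n$. In particular $u\mapsto u\,\partial r$ is injective on $U$.

The ideal $(r)$ of $L_0$ is generated, as an ideal of $J_0$, by the elements $u\cdot r$ with $u$ running through lifts of a homogeneous basis of $U(L_0/J_0)$. These elements are linearly independent modulo $J_0'$, so they are part of a free generating set of $J_0$. Hence $J_0/(r)$ is free, and
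\[
h_{J_0/(r)}^{-1}=h_{J_0}^{-1}+t^{\deg r}h_{L_0/J_0}.
\]
Dividing by $h_{L_0/J_0}$ gives equality in \eqref{hilbert}. This proves $(i)$.

By \eqref{magnus}, and since $U(H)$ is free over $U(\Lie(M_0)/J_0)$, the abelianisation of $J_0/(r)$ embeds in $\Phi/U\partial r$. This module is an extension of $\Omega$ by $Y=F/Uf$.

The element $w_1$ acts injectively on $Y$. Indeed, if $w_1\phi=uf$ with $\phi\in F$, then $uw_2^n\in w_1U$. So $u\in w_1U$ by PBW, and $\phi\in Uf$. Now $H_1(L/J,Y\otimes Y)$ is the kernel of a map $Y\to Y^6$, one of whose components is multiplication by $\pm w_1^n$. Hence $Y\otimes Y$ is free. The module $\Omega$ is tensor-free by Lemma \ref{nil}$(iii)$. So a high tensor power of $\Phi/U\partial r$ has a finite filtration with free quotients. It is therefore free over $U$, and over $U(L_0/J_0)$. This proves $(ii)$.

\underline{Commuting pairs}. Suppose that $(iv)$ fails for $q,c$. Rename these elements $q_1,q_2$, in such a way that $q_2$ has positive length. They commute in $U$, and
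\[
q_1\partial q_2-q_2\partial q_1=u\,\partial r\qquad\text{for some }u\in U .
\]
By Lemma \ref{nil}$(ii)$ we have $uw_i^n\in q_1U+q_2U$ for $i=1,2,3$. The elements $w_1,w_2,w_3$ are linearly independent in $H$. So Lemma \ref{pbw} gives $u=q_1u_1+q_2u_2$ with $u_1,u_2$ homogeneous. Thus $q_1(\partial q_2-u_1\partial r)\in q_2\Phi$.

The element $q_1$ acts injectively on $\Phi/q_2\Phi=(U(H)/q_2U(H))\otimes M$. If $q_1\in U(H)$, this follows from Lemma \ref{pbw}. If $q_1\in U(Q)$, it holds because $M$ is torsion-free, hence free, over $\K[q_1]$. So $\partial q_2-u_1\partial r\in q_2\Phi$. But $q_2\Phi$ is zero in the degree of $q_2$. Hence $\partial q_2=u_1\partial r$, and \eqref{magnus} gives $q_2=0$ in $U(H)$. This is a contradiction.
\end{proof}

To iterate Lemma \ref{step} we make a recursive definition. Let $N$ be an ideal of a graded Lie algebra $G$. We call $(G,N)$ a \emph{tower of height $0$} if $G=\Lie(M)\rtimes Q$ and $N=\Lie(M)$, where $M$ embeds in a tensor-free $Q$-module. We call it a \emph{tower of height $n+1$} if $G$ has an ideal $N_1\subseteq N$ with the following properties.
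\begin{itemize}
\item[(T1)] If $a,b\in N$ are homogeneous, then $(\ad a)^mb\in N_1$ for some $m$.
\item[(T2)] Let $q\in\Pi(G)$ and $b\in G$ be homogeneous, with one of them in $U(N)$. If their images form an independent pair for $G/N_1$, then $[q,b]\notin N_1'$.
\item[(T3)] The pair $(\gr_{N_1}G,\ \gr N_1)$ is a tower of height $n$.
\end{itemize}

\begin{lemma}\label{noncommuting}
Let $(G,N)$ be a tower, and let $(q,b)$ be an independent pair with $q$ or $b$ in $U(N)$. Then $[q,b]\neq0$.
\end{lemma}

\begin{proof}
Suppose that the height is $0$. If one of $q,b$ lies in $U(Q)$, then it acts injectively on tensors of positive length, and we are done. Otherwise both lie in $T(M)$. Commuting homogeneous elements of $T(M)$ are scalar multiples of powers of one element. So $[q,b]=0$ would give $q\in\K[b]$, by Lemma \ref{irred}.

Now let the height be positive. Consider the initial forms $\bar q,\bar b$ in $\gr U(G)=U(\gr_{N_1}G)$. After subtracting a multiple of some $b^{p^i}$ from $q$ if necessary, they form an independent pair. If one of them lies in $U(\gr N_1)$, then $[\bar q,\bar b]\neq0$ by induction. Otherwise (T2) applies to the original pair.
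\end{proof}

\begin{lemma}\label{tower}
Let $(G,N)$ be a tower, and let $a,b\in N$ be homogeneous and linearly independent. There are polynomials $r$ in $a,b$, of arbitrarily large degree, such that $r$ is inert in $G$ and $(G/(r),N/(r))$ is a tower.
\end{lemma}

\begin{proof}
In height $0$ this is Lemma \ref{step}, with $N_1=J_0/(r)$. Condition (T3) holds because $N_1$ is free, so that the associated graded algebra is $\Lie(N_1/N_1')\rtimes(L_0/J_0)$.

In positive height, choose $m\geq1$ with $a_1=(\ad a)^mb\in N_1$, and put $b_1=[a,a_1]$. These elements are nonzero by Lemma \ref{noncommuting}. They have different degrees, so their initial forms in $\gr N_1$ are linearly independent. Induction provides a polynomial $\bar r$ in these initial forms. Let $r$ be the same polynomial in $a_1,b_1$. Its initial form is $\bar r$.

By Lemma \ref{degenerate}, $r$ is inert and the ideal $N_1/(r)$ of $G/(r)$ satisfies (T3). Conditions (T1) and (T2) are inherited, since $r\in N_1'$.
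\end{proof}

Let $\cG$ consist of the Lie algebras $G$, graded by degree, for which $(G,G)$ is a tower. It contains the free Lie algebra on two generators: take $Q=0$, and note that length and degree agree. Part $(ii)$ of Theorem \ref{lie} is Lemma \ref{tower}.

For part $(i)$, put $Y=\Pi(G)/(\Pi(G)\cap\K[a])$. The map $\ad a$ is injective on $Y$. This follows from Lemma \ref{noncommuting}, since $[a,q]$ lies in $G$ and has degree greater than $\deg a$.

Left multiplication by $a$ on $U(G)/U(G)a$ is induced by $\ad a$. By the restricted PBW theorem, this module has a filtration whose graded module is the truncated symmetric algebra $\mathrm{Sym}(Y)/(y^p:y\in Y)$. The element $a$ acts on it as a derivation. Let $u$ be a nonconstant element of this algebra, written in terms of a homogeneous basis of $Y$. Let $n$ be the largest degree of a variable that occurs in $u$. The part of $a\cdot u$ that involves variables of degree $n+\deg a$ is
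\[
\sum_{\deg y=n}\frac{\partial u}{\partial y}\,[a,y]\neq0 .
\]
So $a$ acts injectively on $U_+(G)/U(G)a$. This completes the proof of Theorem \ref{lie}.

\section{Proof of Theorem \ref{main}}

Fix an odd prime $p$ and an embedding of $k$ in $\overline{\Q}_p$. Fix a basis $\cB^0$ of the free Lie ring on $x,y$ that consists of Lie monomials. We also regard its elements as commuting indeterminates, and we let $\K$ be an algebraic closure of $\overline{\mathbb{F}}_p(\cB^0)$. We write $|g|$ for the length of a Lie monomial $g$. For $\cB\subseteq\cB^0$, the subsets $\cB_n$, $\cB_{\leq n}$ and $\cB_{>n}$ are defined by length.

Let $\cO$ be the ring of integers of a finite extension of $\Q_p$ in $\overline{\Q}_p$, with uniformiser $\pi$ and residue field $\kappa\subseteq\overline{\mathbb{F}}_p$. Let $R$ be a torsion-free, $\pi$-adically complete, unital $\cO$-algebra with $[R,R]\subseteq pR$. Put
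\[
\{a,b\}=p^{-1}[a,b].
\]
This induces a Poisson bracket on the commutative ring $P=R/\pi R$. We write $\bar a$ for the image of $a$ in $P$. Given elements $x,y\in R$, we evaluate Lie monomials in $P$ by means of this bracket.

A \emph{model} consists of such $R,x,y$, together with a set $\cB\subseteq\cB^0$ containing $x$ and $y$, a number $d\in\{0,1,\dots,\infty\}$, and a graded quotient $G$ of the free Lie algebra on $x,y$ over $K=\kappa(\cB_{\leq d})$. We require the following.
\begin{itemize}
\item[(M1)] The set $\cB$ is a basis of $G$, and $\K\otimes_KG\in\cG$.
\item[(M2)] Evaluation identifies $P$ with the polynomial ring $K[\cB_{>d}]$. We put $P_n=P\cap\kappa(\cB_{\leq n})$.
\item[(M3)] If a Lie monomial $w$ of length $n$ equals $\sum_{g\in\cB_n}c_gg$ in $G$, then the elements $c_g$ and $w-\sum c_gg$ of $P$ lie in $P_{n-1}$.
\end{itemize}

Since $P$ is a domain, so is $R[1/p]$. To obtain a first model, take the free Lie algebra on $x,y$ over $\Z_p$, multiply its bracket by $p$, and complete the enveloping algebra. By PBW this is a model with $\cB=\cB^0$, $d=0$ and $G$ free.

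The \emph{order} of a nonzero $1$-form $\omega=\sum_{g\in\cB}f_g\,dg$ is the largest $|g|$ with $f_g\neq0$. The zero form has order $0$. If $\ord\omega\leq n$, put
\[
\sigma_n(\omega)=\sum_{|g|=n}f_g\otimes g\in P\otimes_KG .
\]
For $n=\ord\omega$ this is the \emph{symbol} $\sigma(\omega)$. The order and the symbols of $f\in P$ are those of $df$. We say that $f$ is \emph{quasilinear of order $n$}, where $n>d$, if $f=\sum_{|g|=n}c_gg+f'$ with $c_g\in K$ and $f'\in P_{n-1}$.

\begin{lemma}\label{symbols}
Let $f,h\in P$.

$(i)$ If $\ord f\leq i$ and $\ord h\leq j$, where $i,j\geq1$, then $\ord\{f,h\}\leq i+j$ and $\sigma_{i+j}\{f,h\}=[\sigma_if,\sigma_jh]$.

$(ii)$ Suppose in addition that $f\in P_{\max(i,d)}$ and $h\in P_{\max(j,d)}$, and that $\sigma_if,\sigma_jh\in G$. Then $\{f,h\}\in P_{\max(i+j,d)}$. If $i+j>d$, then $\{f,h\}$ is quasilinear of order $i+j$.

$(iii)$ If $\{f,h\}\neq0$, then $\ord\{f,h\}>\ord f>0$.
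\end{lemma}

\begin{proof}
Partial derivatives commute, so they do not increase the order. Parts $(i)$ and $(ii)$ now follow from (M3) and the formula
\[
\{f,h\}=\sum_{g,g'\in\cB}\frac{\partial f}{\partial g}\frac{\partial h}{\partial g'}\{g,g'\}.
\]

For $(iii)$ we work over the fraction field of $P$, which is a subfield of $\K$. The forms $df$ and $dh$ are linearly independent. Choose $\lambda$ so that the symbol of $\omega=dh-\lambda\,df=\sum f_g\,dg$ is not proportional to $\sigma(f)$. The Lie derivative of $\omega$ along $\{f,\cdot\}$ is
\[
d\{f,h\}-\{f,\lambda\}\,df=\sum\{f,f_g\}\,dg+\sum f_g\,d\{f,g\}.
\]
By $(i)$, its part of order $\ord f+\ord\omega$ is $[\sigma(f),\sigma(\omega)]$. This is nonzero by Theorem \ref{lie}$(i)$.
\end{proof}

A \emph{Poisson module} is a $P$-module $C$ with a $\kappa$-bilinear Lie action of $P$ such that $\{f,hc\}=\{f,h\}c+h\{f,c\}$ and $\{fh,c\}=f\{h,c\}+h\{f,c\}$. A word $u$ in $x,y$ acts on $C$ as the corresponding composite of $\{x,\cdot\}$ and $\{y,\cdot\}$.

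\begin{lemma}\label{module}
Let $C$ be a Poisson module generated by $c$. Let $C_n$ be the $P$-span of the elements $uc$, where $u$ is a word of length at most $n$. Then $C=\bigcup C_n$, and $\gr C$ is a cyclic $P\otimes_KU(G)$-module. If $\ord f\leq i$, then $\{f,C_n\}\subseteq C_{n+i}$, and $\{f,\cdot\}$ acts on $\gr C$ as $\sigma_i(f)$.
\end{lemma}

\begin{proof}
The operators $\{x,\cdot\}$ and $\{y,\cdot\}$ induce $P$-linear maps of degree $1$ on $\gr C$. A Lie monomial acts as the corresponding commutator of these operators. The map $f\mapsto\{f,c'\}$ is a derivation for each $c'\in C$, so
\[
\{f,c'\}=\sum_{g\in\cB}\frac{\partial f}{\partial g}\{g,c'\}.
\]
Apply this to a Lie monomial $f=w$. By (M3), the element $w-\sum c_gg$ of the free Lie algebra over $K$ acts as zero on $\gr C$. These elements span the defining ideal of $G$. All the assertions now follow from the displayed formula.
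\end{proof}

We next describe three ways to modify a model. Each comes with a homomorphism of algebras that respects $x$ and $y$.

\begin{lemma}\label{modify}
Let $R$ be a model.

$(i)$ If $\cO'\supseteq\cO$ is a larger ring of integers, then $R\otimes_{\cO}\cO'$ is a model.

$(ii)$ If $d\leq d'\leq\infty$, then $R$ embeds in a model $R'$ with data $\cB$, $d'$ and $\kappa(\cB_{\leq d'})\otimes_KG$. We have $R\cap\pi R'=\pi R$.

$(iii)$ Let $\rho\in R$. Suppose that $\bar\rho$ is quasilinear of order $N>\max\{d,1\}$ and that $r=\sigma_N(\bar\rho)$ is inert in $G$, with $\K\otimes_KG/(r)\in\cG$. Then $R$ maps to a model in which $\rho=0$. It has the same $\cO$ and $d$, and its Lie algebra is $G/(r)$.
\end{lemma}

\begin{proof}
Part $(i)$ is clear.

$(ii)$ Let $\Sigma_n$ be the preimage of $P_{d'}\setminus\{0\}$ in $R/\pi^nR$, where $P_\infty=P$. Its elements are not zero divisors, since $\pi^iR/\pi^{i+1}R\cong P$. It is an Ore set, since every inner derivation of $R/\pi^nR$ is nilpotent. Let $R'$ be the inverse limit of the localisations $\Sigma_n^{-1}(R/\pi^nR)$. Localisation is exact. So $R'$ is complete and torsion-free, with $R'/\pi R'=\kappa(\cB_{\leq d'})[\cB_{>d'}]$. The ring $R'/pR'$ is a localisation of $R/pR$, so it is commutative.

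$(iii)$ Let $\cI$ be the smallest ideal of $R$ with $\rho\in\cI$ and $\{R,\cI\}\subseteq\cI$. Since $[R,\cI]\subseteq p\cI$, the quotient $C=\cI/\pi\cI$ is a Poisson module. It is generated by the class $c$ of $\rho$. The natural map $\theta:C\to P$ satisfies
\begin{equation}\label{peiffer}
\theta(\alpha)\beta=\theta(\beta)\alpha,\qquad\{\theta(\alpha),\beta\}=-\{\theta(\beta),\alpha\}\qquad(\alpha,\beta\in C).
\end{equation}
We claim that $\theta$ is injective.

By Lemma \ref{symbols}, for each word $u$ the element $\theta(uc)$ is quasilinear of order $N+|u|$, with $\sigma_{N+|u|}$ equal to $u\cdot r$. So Lemma \ref{module} and the second identity in \eqref{peiffer} give $(u\cdot r)vc=-(v\cdot r)uc$ in $\gr C$. Choose words $u_i$ such that the $u_i\cdot r$ form a basis of the ideal $(r)$ of $G$. By Lemma \ref{crossed}, the elements $c_i=u_ic$ span $\gr C$ over $P$. Hence they span $C$.

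Choose $\cB'\subseteq\cB$ that maps to a basis of $G/(r)$. Then $\cB'$ contains $\cB_{\leq N-1}$. By quasilinearity, $P$ is the polynomial ring over $K$ in $\cB'_{>d}$ and the $\theta(c_i)$. So the $P$-linear relations between the $\theta(c_i)$ are generated by the Koszul relations. These hold between the $c_i$, by the first identity in \eqref{peiffer}. This proves the claim.

Thus $\cI\cap\pi R=\pi\cI$, and $R/\cI$ is torsion-free. Its reduction modulo $\pi$ is $P/\theta(C)=K[\cB'_{>d}]$. Its completion is torsion-free and has the same reduction. Condition (M3) passes to the quotient because the $\theta(c_i)$ are quasilinear. So this completion is the required model.
\end{proof}

To apply Lemma \ref{modify}$(iii)$ we need elements with independent symbols in an arbitrary nonabelian Lie subalgebra. This is not automatic, since residues may be $p$-th powers or may Poisson commute. We find such elements by studying inner derivations.

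In the next three lemmas $R$ is a model with $d=\infty$, so that $P=K$ is a field. Let $\cD$ be the $\cO$-algebra of operators on $R$ generated by the left multiplications $L_a$ and the derivations $H_a=\{a,\cdot\}$. We have
\[
[H_a,L_b]=L_{\{a,b\}},\qquad [H_a,H_b]=H_{\{a,b\}},\qquad H_{ab}=L_aH_b+(L_b-pH_b)H_a .
\]
So $\cD/\pi\cD$ is a Poisson module under composition on the left, generated by $1$. We filter it as in Lemma \ref{module}.

\begin{lemma}\label{faithful}
We have $\gr(\cD/\pi\cD)=U(G)$, and $\cD/\pi\cD$ acts faithfully on $P$.
\end{lemma}

\begin{proof}
Let $T$ be a left $P$-linear combination of words of length at most $n$ in $\{x,\cdot\}$ and $\{y,\cdot\}$. Suppose that its part of length $n$ defines a nonzero element $u\in U(G)$. By Lemma \ref{module}, it suffices to show that $T$ is nonzero on $P$.

By Theorem \ref{lie}, $\K\otimes_KG$ has inert elements $r$ of arbitrarily large degree $N$. If $N>n$, then $u\cdot r\neq0$ by the definition of inertness. So $u\cdot g\neq0$ for some $g\in\cB_N$. If $N$ also exceeds the orders of the coefficients of $T$, then $\sigma_{N+n}(Tg)=u\cdot g\neq0$.
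\end{proof}

For $0\neq T\in\cD$, let $\nu(T)$ be the largest $j$ with $T(R)\subseteq\pi^jR$. By Lemma \ref{faithful} we have $\pi^{-\nu(T)}T\in\cD$. Let $\sigma(T)\in U(G)$ be the leading term of the image of this operator in $\cD/\pi\cD$. Since $U(G)$ is a domain, $\nu(ST)=\nu(S)+\nu(T)$ and $\sigma(ST)=\sigma(S)\sigma(T)$. We put $\nu(0)=\infty$.

\begin{lemma}\label{cartier}
If $a\in R\setminus\cO$, then $\ad a\neq0$ and $\sigma(\ad a)\in G$.
\end{lemma}

\begin{proof}
Every element of $P\setminus\kappa$ has the form $f^q$, where $q$ is a power of $p$ and $df\neq0$. By successive approximation we may therefore write
\[
a=\lambda+\sum_i\pi^if_i^{q_i}.
\]
Here $\lambda\in\cO$, the index $i$ runs through a nonempty set of nonnegative integers, each $q_i$ is a power of $p$, and $d\bar f_i\neq0$.

The operators $L_f$ and $H_f$ commute. Since $p$ is odd, $\binom qlp^l$ is divisible by $qp^2$ for all $l\geq2$. Hence
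\[
\ad(f^q)=L_f^q-(L_f-pH_f)^q\in qp\,L_f^{q-1}H_f+qp^2\cD .
\]
Let $e$ be the least $\pi$-adic valuation of the numbers $\pi^iq_ip$, and consider the finitely many $i$ that attain it. Their $q_i$ are distinct. The operator $\pi^{-e}\ad a$ preserves $R$. It acts on $P$ as $\sum_i c_i\bar f_i^{\,q_i-1}\{\bar f_i,\cdot\}$, summed over these $i$, with $c_i\in\kappa^*$. This equals $\sum_g h_g\{g,\cdot\}$, where
\[
\omega=\sum_ic_i\bar f_i^{\,q_i-1}d\bar f_i=\sum_gh_g\,dg .
\]

The Cartier operator \cite[\S9.2]{GS} is additive and $p^{-1}$-linear on closed forms. It kills $df$, and for $q>1$ it sends $f^{q-1}df$ to $f^{q/p-1}df$. A suitable power of it therefore sends $\omega$ to a nonzero multiple of $d\bar f_i$, for the $i$ with $q_i$ largest. So $\omega\neq0$. By Lemma \ref{faithful}, $\ad a\neq0$ and $\sigma(\ad a)=\sigma(\omega)\in G$.
\end{proof}

\begin{lemma}\label{bracket}
Let $A$ be a nonabelian Lie subalgebra of $R[1/p]$ over $\cO[1/p]$. Then there are $f,h\in A\cap R$ with $\{\bar f,\bar h\}\neq0$.
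\end{lemma}

\begin{proof}
Let $a,b\in A\cap R$ with $[a,b]\neq0$. Put $T=\pi^{-\nu(\ad a)}\ad a$ and $\alpha=\sigma(T)$. Then $\alpha\in G$ by Lemma \ref{cartier}. We claim that
\begin{equation}\label{growth}
T(A\cap R)\not\subseteq\pi R .
\end{equation}

Every operator in the coset $\ad b+\cD T$ sends $a$ to $[b,a]\neq0$. So $\nu$ is bounded on this coset. Choose $S$ in the coset with $j=\nu(S)$ maximal and, subject to this, with $\deg\sigma(S)$ minimal. Then $\sigma(S)\notin U(G)\alpha$, for otherwise we could cancel the leading term of $S$. Also $\sigma(S)\in U_+(G)$, because $S(1)=0$. By Theorem \ref{lie}$(i)$,
\[
\sigma(T^nS)=\alpha^n\sigma(S)\notin U(G)\alpha\qquad\text{for all }n .
\]
So no element of $\cD T$ cancels the leading term of $T^nS$. That is, $\nu\leq j$ on the coset $T^nS+\cD T$.

This coset contains $\ad(T^nb)$, since $\ad(Tc)=[T,\ad c]$ for all $c\in R$. Hence $T^nb\notin\pi^{j+1}R$ for all $n$. If \eqref{growth} were false, we would have $T(A\cap R)\subseteq\pi(A\cap R)$, and so $T^nb\in\pi^nR$. This proves \eqref{growth}.

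Choose $f\in A\cap R$ with $Tf\notin\pi R$. Then $[f,a]\neq0$. Also $d\bar f\neq0$, because $T$ induces a derivation of $P$. So $\nu(H_f)=0$ by Lemma \ref{faithful}. Now apply \eqref{growth} to the pair $f,a$ in place of $a,b$. It gives $h\in A\cap R$ with $\{f,h\}\notin\pi R$.
\end{proof}

We can now carry out one step of the construction.

\begin{lemma}\label{impose}
Let $R$ be a model with $d<\infty$, and let $k_0$ be a dense subfield of $\cO[1/p]$. Let $u,v,z\in R[1/p]$ with $[u,v]\neq0$. Then $R$ maps to a model $R'$ over $\cO$, with $d\leq d'<\infty$, such that in $R'[1/p]$ the element $z$ lies in the Lie algebra over $k_0$ generated by $u$ and $v$.
\end{lemma}

\begin{proof}
Let $A$ be the Lie algebra over $\cO[1/p]$ generated by $u$ and $v$. Embed $R$ in a model with $d=\infty$ and apply Lemma \ref{bracket}. Together with Lemma \ref{symbols}$(iii)$, this gives $f,h\in A\cap R$ whose residues have different positive orders.

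Return to $R$, and increase $d$ by a finite amount so that $\bar f,\bar h\in K$. Their symbols $a,b$ are linearly independent homogeneous elements of $G$. By Theorem \ref{lie}$(ii)$ there is an inert polynomial $r$ in $a,b$, of degree $N>d$, with $\K\otimes_KG/(r)\in\cG$.

Let $\rho\in A\cap R$ be the same polynomial in $f,h$, evaluated with the bracket $\{\,,\}$. By Lemma \ref{symbols}, $\bar\rho$ is quasilinear of order $N$ with symbol $r$. The element $\rho$ is a linear combination of iterated commutators of $u$ and $v$. By density we may move its coefficients into $k_0$ without changing $\bar\rho$. Choose $m$ with $p^mz\in\pi R$, and apply Lemma \ref{modify}$(iii)$ to $\rho-p^mz$.
\end{proof}

List all triples of elements of the free algebra $k\langle x,y\rangle$ as $(u_n,v_n,z_n)$, for $n\geq1$. Let $k_n\subseteq k$ be the field generated by the coefficients of the first $n$ triples. Its closure in $\overline{\Q}_p$ is a finite extension of $\Q_p$. Let $\cO_n$ be the ring of integers of that closure.

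Let $R_0$ be our first model, with $d$ increased to $2$. Then $\{x,y\}$ is a unit of $R_0$. To pass from $R_{n-1}$ to $R_n$, first extend scalars to $\cO_n$. If the images of $u_n$ and $v_n$ commute, do nothing more. Otherwise apply Lemma \ref{impose} to $u_n,v_n,z_n$ and $k_n$.

The direct limit of the rings $R_n[1/p]$ is a $k$-algebra and a domain, and $[x,y]$ is a unit in it. Let $D$ be the unital $k$-subalgebra generated by $x$ and $y$. It is a noncommutative domain.

Let $u,v,z\in D$ with $[u,v]\neq0$. They are the images of some triple $(u_n,v_n,z_n)$, and $u_n,v_n$ did not commute at stage $n$. So $z$ lies in the Lie algebra over $k$ generated by $u$ and $v$. This proves $(i)$.

Let $0\neq a\in D$, and suppose that the subalgebra $aD$ is commutative. Then $a\cdot ab=ab\cdot a$ for all $b$, so $a$ is central. Hence $a^2[x,y]=[ax,ay]=0$, which is false. So $aD$ is noncommutative, and $aD=D$ by $(i)$. Thus $D$ is a division algebra.

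It remains to prove $(ii)$. Let $z\in Z(D)$. Up to a power of $p$, it is the image of an element $z'\in R_n$ that commutes with $x$ and $y$. Suppose that $z'\notin\cO_n$, and pass to $d=\infty$. By Lemma \ref{cartier}, a scalar multiple of $\ad z'$ induces a nonzero derivation of $P=\kappa(\cB)$. But this derivation kills every Lie monomial in $x,y$, a contradiction. Hence $Z(D)\subseteq\bigcup_n\cO_n[1/p]$.

Now let $z\in D$ be algebraic over $Z(D)$. Then $z$ is the image of an element $z'\in R_n[1/p]$ that is algebraic over $\cO_n[1/p]$, for some $n$. Suppose that $z'\notin\cO_n[1/p]$. By completeness $z'=\lambda+\pi^if$, with $\lambda\in\cO_n[1/p]$, $f\in R_n$ and $\bar f\notin\kappa$. Then $\bar f$ is algebraic over $\kappa$, which contradicts (M2). So $z$ is central. This completes the proof of Theorem \ref{main}.

\section{Proof of Corollary \ref{maximal}}

Proper subalgebras are commutative by Theorem \ref{main}$(i)$, so each lies in a maximal subfield of $D$. A maximal subfield is a maximal commutative subalgebra. Any larger subalgebra is therefore noncommutative, and equals $D$. Hence the maximal subalgebras are the maximal subfields.

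By Kaplansky's theorem \cite{K}, a division algebra with a polynomial identity is finite dimensional over its centre. So $D$ has no such identity, by Theorem \ref{main}$(ii)$.

\section{Proof of Corollary \ref{closed}}

If $k$ is countable, apply Theorem \ref{main}. Conversely, a noncommutative algebra whose proper subalgebras are commutative is generated by two elements. Amitsur \cite{Am} proved that a division algebra which is finitely generated as an algebra over an uncountable field $k$ is algebraic over $k$. If $k$ is algebraically closed, such a division algebra equals $k$.

\end{document}
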